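\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1in]{geometry}
\usepackage[british]{babel}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\adj}{\mathrm{adj}}

\title{On the finite basis problem for virtually abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper concerns the laws of virtually abelian groups. By a theorem of S.~Oates and M.~B.~Powell, the laws of a finite group are consequences of finitely many of them. We show that this theorem does not extend to crystallographic groups: we give an explicit finite metabelian group $P$ such that neither the wreath product $\Z \wr P$ nor a certain crystallographic group $\Z^{288} \rtimes P$ has a finite basis of laws.

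It follows that there is a closed flat manifold whose fundamental group has no finite basis of laws, and that the questions of A.~L.~Shmel'kin on laws of polycyclic groups and of matrix groups have negative answers even for virtually abelian groups. We also show that the identities of the regular representation of $P$ over $\Z$ have no finite basis, in contrast with representations of finite groups over fields.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

The purpose of this paper is to decide whether the laws of a virtually abelian group must have a finite basis. Abelian groups and finite groups both have this property, and extensions of the former by the latter are among the most elementary groups for which the problem makes sense. In the first issue of the Kourovka Notebook (1965), A.~L.~Shmel'kin asked whether a finite basis exists for every polycyclic group, and for every matrix group, at least in characteristic zero \cite[Problems 1.86 and 1.87]{kourovka}; no solutions are recorded in the 2026 edition. We show that a finite basis may fail to exist for a soluble group that contains $\Z^d$ with finite index.

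We begin with some definitions. Write $F_m$ for the free group of rank $m$. A word $s \in F_m$ is a \emph{law (in $m$ variables)} of a group $G$ if $s(g_1,\ldots,g_m) = 1$ for all $g_1,\ldots,g_m \in G$. The group $G$ is \emph{finitely based} if it has a finite set of laws such that any group satisfying these satisfies all the laws of $G$. Similarly, let $W$ be a right $\Z\Gamma$-module for a group $\Gamma$. An element $\alpha \in \Z F_m$ is an \emph{identity (in $m$ variables)} of $W$ if $\alpha(g_1,\ldots,g_m) \in \Z\Gamma$ annihilates $W$ for all $g_1,\ldots,g_m \in \Gamma$. The module $W$ is \emph{finitely based} if it has a finite set of identities such that any module, for any group, satisfying these satisfies all the identities of $W$. We use the conventions $x^y = y^{-1}xy$, $[x,y] = x^{-1}x^y$ and $[x,y,z] = [[x,y],z]$.

\subsection{Previous results}

We list the results closest to ours, and refer to the surveys \cite{gksurvey,drensky} for more.

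\begin{description}

\item[Finite groups] Every finite group is finitely based, by a theorem of S.~Oates and M.~B.~Powell \cite{op}.

\item[Nilpotent-by-abelian groups] Nilpotent groups are finitely based (R.~C.~Lyndon \cite{lyndon}), and so are metabelian groups (D.~E.~Cohen \cite{cohen}). A.~N.~Krasil'nikov \cite{krasilnikov} extended both results to groups with nilpotent commutator subgroup, and deduced that connected matrix groups are finitely based. Thus every matrix group has a finitely based subgroup of finite index.

\item[Abelian-by-finite groups] Let $P$ be a finite group. By a theorem of G.~Higman \cite{higman}, finitely many laws define the class of \emph{all} extensions of abelian groups by groups satisfying the laws of $P$. A particular extension of an abelian group by $P$ has further laws, coming from identities of the corresponding module. Over a \emph{field}, the identities of any representation of a finite group are finitely based, by a theorem of S.~M.~Vovsi and Nguyen Hung Son \cite{vovsi}.

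\item[Negative results] The existence of groups that are not finitely based was proved in 1970 by A.~Yu.~Ol'shanskii \cite{olshanskii}, S.~I.~Adian \cite{adian} and M.~R.~Vaughan-Lee \cite{vl}. C.~K.~Gupta and A.~N.~Krasil'nikov \cite{gk} constructed non-finitely based varieties of representations in characteristic $2$, and applied them to varieties of groups. Recently Z.~Gao and Y.~Zhou \cite{gz} described a minimal non-finitely based variety, generated by a locally finite group. As far as we know, none of these varieties is generated by a virtually abelian group.

\end{description}

\subsection{The counterexample}

The first three items above suggest that virtually abelian groups should be finitely based. Our main result says that they need not be.

\begin{thm} \label{t:main}
There exist a finite metabelian group $P$ and a faithful $\Z P$-module $A \cong \Z^{288}$ such that neither the crystallographic group $A \rtimes P$ nor the wreath product $\Z \wr P$ is finitely based.
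\end{thm}

The group $P$ and the module $A$ are defined as follows, and are fixed throughout the paper.

\begin{defn} \label{d:P}
Let $H = \Z/4 \times \Z/4 \times \Z/2$, and let $H_0 = \{ (2a,2b,c) \mid a,b,c \in \F_2 \}$, a subgroup of index $4$ in $H$.
\begin{enumerate}[label=(\alph*)]
\item Let $M$ be the additive group of functions $\varphi: H \to \F_2$ such that, for each $h \in H$, the function $(a,b,c) \mapsto \varphi(h+(2a,2b,c))$ is a linear combination of $1$, $a$, $b$, $c$ and $ab$. The group $H$ acts on $M$ by $\varphi^h(h') = \varphi(h+h')$.
\item Let $D = \Z/3 \times \Z/3$, and let $(h_1,h_2,h_3) \in H$ act on $D$ by multiplying the two coordinates by $(-1)^{h_1}$ and $(-1)^{h_2}$. The kernel of this action is $H_0$.
\item Let $P = (M \times D) \rtimes H$, a group of order $2^{25} \cdot 3^2$.
\item Let $A$ be the $\Z P$-module induced from the character $\varphi \mapsto (-1)^{\varphi(0)}$ of $M$. Thus $A$ has a generator $a_0$ with $a_0 \varphi = (-1)^{\varphi(0)} a_0$ for all $\varphi \in M$, and the $288$ elements $a_0 g$, for $g \in D \rtimes H$, form a $\Z$-basis of $A$.
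\end{enumerate}
\end{defn}

We deduce Theorem~\ref{t:main} from the following more precise statement.

\begin{thm} \label{t:Bn}
Let $n \geq 6$ with $n \equiv 2 \pmod 4$. Then there exist a word $s_n \in F_{2n+4}$ and a finite group $B_n$ such that
\begin{enumerate}[label={\textup{(\roman*)}}]
\item \label{i:law} $s_n$ is a law of $\Z \wr P$;
\item \label{i:fail} $s_n$ is not a law of $B_n$; and
\item \label{i:local} if $3m < n$, then every law of $A \rtimes P$ in $m$ variables is a law of $B_n$.
\end{enumerate}
\end{thm}

Part \ref{i:law} is proved in Section~\ref{s:identities}. Parts \ref{i:fail} and \ref{i:local}, and then Theorem~\ref{t:main}, are proved in Section~\ref{s:Bn}.

\subsection{Consequences}

The group $A \rtimes P$ is polycyclic, and embeds in $GL_{289}(\Z)$ as a group of affine transformations. It is therefore a counterexample for both of Shmel'kin's questions. We also obtain a torsion-free example, and show that the theorem of Vovsi and Nguyen Hung Son does not extend to integer coefficients. Finally, we show that the Oates--Powell theorem is not uniform among finite groups with an abelian subgroup of bounded rank and bounded index.

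\begin{cor} \label{c:more} ~
\begin{enumerate}[label={\textup{(\roman*)}}]
\item \label{i:flat} There exists a closed flat Riemannian manifold whose fundamental group is polycyclic and not finitely based.
\item \label{i:rep} The $\Z P$-modules $\Z P$ and $A$ are not finitely based.
\item \label{i:finite} The number of variables needed in a basis for the laws of the finite group $C_{2^r} \wr P$ tends to infinity as $r \to \infty$.
\end{enumerate}
\end{cor}

The proof of Corollary~\ref{c:more} is given in Section~\ref{s:cor}.

\subsection{The method}

Our starting point is M.~Valiunas' proof that abelian-by-polycyclic groups are equationally Noetherian \cite[\S 3]{valiunas}. There, an equation over a split extension $A \rtimes P$ is separated into an equation over $P$ and a linear condition. The linear conditions in $m$ variables are then studied for all homomorphisms $F_m \to P$ at once, over a single Noetherian quotient of $\Z F_m$. We apply the same reduction to laws, where the relevant quotient is the image of $\Z F_m$ in $\prod_{F_m \to P} \Z P$. For each $m$ this ring has finite rank over $\Z$. The issue is whether it keeps acquiring new relations as $m$ grows.

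We show that it does by reducing modulo $2$. After a rescaling, certain $\pm 1$-valued functions on a set of homomorphisms to $P$ reduce to expressions in the elements $p_{ij} = x_iy_j+x_jy_i$ of an exterior algebra over $\F_2$. These elements satisfy $p_{12}p_{23} \cdots p_{n1} = 0$, and this relation does not follow from relations of smaller degree. The main work is to lift this relation to an identity of $\Z P$, and to show that identities in few variables only detect relations of small degree.

The special behaviour of such cycles in characteristic $2$ is known in other settings. It is closely related to the indecomposability of traces of long products of matrices, proved by M.~Domokos, S.~G.~Kuzmin and A.~N.~Zubkov \cite{dkz}. Cycles were also used by K.~Ganapathy \cite{ganapathy}, building on work of J.~Draisma, A.~N.~Krasil'nikov and R.~Krone, to construct non-Noetherian $GL$-algebras. Our proof of Theorem~\ref{t:main} does not rely on these results.

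\section{Laws of split extensions} \label{s:split}

In this section we record the passage between laws of groups and identities of modules.

Let $W$ be a right $\Z\Gamma$-module. We write elements of $W \rtimes \Gamma$ as pairs $(g,w)$, so that $(g,w)(g',w') = (gg',wg'+w')$ and $(g,w)^{-1} = (g^{-1},-wg^{-1})$. By induction on length, for each $s \in F_m$ there are elements $\partial_1 s, \ldots, \partial_m s \in \Z F_m$ (a version of the Fox derivatives), independent of $\Gamma$ and $W$, such that
\begin{equation} \label{e:fox}
s\big((g_1,w_1),\ldots,(g_m,w_m)\big) = \Big( s(g_1,\ldots,g_m),\ \sum_{i=1}^m w_i \cdot \partial_i s(g_1,\ldots,g_m) \Big);
\end{equation}
compare \cite[\S 3]{valiunas}. Hence $s$ is a law of $W \rtimes \Gamma$ if and only if $s$ is a law of $\Gamma$ and all the $\partial_i s$ are identities of $W$.

\begin{lem} \label{l:transfer}
Let $A'$ be a $\Z P$-module and let $W$ be a $\Z\Gamma$-module on which $\Gamma$ acts faithfully. If every identity of $A'$ in $m$ variables is an identity of $W$, then every law of $A' \rtimes P$ in $m$ variables is a law of $W \rtimes \Gamma$.
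\end{lem}

\begin{proof}
Let $s \in F_m$ be a law of $A' \rtimes P$. Then $s-1$ and the $\partial_i s$ are identities of $A'$, and hence of $W$. As $\Gamma$ acts faithfully, $s$ is a law of $\Gamma$, and the result follows from \eqref{e:fox}.
\end{proof}

Given $u \in F_m$ and $\alpha = \sum_\ell n_\ell f_\ell \in \Z F_m$, with $n_\ell \in \Z$ and $f_\ell \in F_m$, we write $u^\alpha = \prod_\ell (u^{f_\ell})^{n_\ell}$, the product being taken in any fixed order. If a substitution $(g_i,w_i)_{i=1}^m$ in $W \rtimes \Gamma$ sends $u$ to an element $w \in W$, then it sends $u^\alpha$ to $w \cdot \alpha(g_1,\ldots,g_m)$. Since $\Z \wr P = \Z P \rtimes P$, this gives the following.

\begin{lem} \label{l:power}
If $u$ is a law of $P$ and $\alpha$ is an identity of the module $\Z P$, then $u^\alpha$ is a law of $\Z \wr P$. \qed
\end{lem}

\section{Identities of the regular representation} \label{s:identities}

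Here we construct the words $s_n$ and prove Theorem~\ref{t:Bn}\ref{i:law}. From now on $n \geq 6$ is an integer with $n \equiv 2 \pmod 4$, and the indices in a sequence of length $n$ are read modulo $n$.

\subsection{Cyclic products of determinants}

Given $\omega_1,\ldots,\omega_n \in \Z^2$, we set
\[
\delta(\omega_1,\ldots,\omega_n) = \prod_{j=1}^n \det(\omega_j,\omega_{j+1}).
\]
Let $\Omega = \{ (0,0), (1,0), (0,1), (-1,-1) \}$, a set of representatives for $\Z^2$ modulo $2$. Any two distinct non-zero elements of $\Omega$ form a basis of $\Z^2$, so the determinant takes values in $\{0,\pm 1\}$ on $\Omega \times \Omega$.

\begin{lem} \label{l:det} ~
\begin{enumerate}[label={\textup{(\roman*)}}]
\item \label{i:det-sign} If $\omega_1,\ldots,\omega_n \in \Omega$, then
\[
\delta(\omega_1,\ldots,\omega_n) = - \prod_{j \text{ odd}} (-1)^{\det(\omega_j,\omega_{j+2})} \prod_{j=1}^n |\det(\omega_j,\omega_{j+1})|.
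\]
\item \label{i:det-rel} For each pair $1 \leq i < j \leq n$ there exist a sign $\sigma_{ij} = \pm 1$ and an ordering $\ell_{ij}(1), \ldots, \ell_{ij}(n-2)$ of $\{1,\ldots,n\} \setminus \{i,j\}$ such that
\[
\delta(\omega_1,\ldots,\omega_n) = \sum_{i<j} \sigma_{ij} \det(\omega_i,\omega_j)^2 \, \delta(\tau_1,\omega_{\ell_{ij}(1)},\ldots,\omega_{\ell_{ij}(n-2)},\tau_2)
\]
for all $\omega_1,\ldots,\omega_n \in \Z^2$ and every basis $\tau_1,\tau_2$ of $\Z^2$.
\end{enumerate}
\end{lem}

\begin{proof} ~
\begin{enumerate}[label=(\roman*)]
\item We may assume that all the $\omega_j$ are non-zero and that $\omega_j \neq \omega_{j+1}$ for all $j$, as otherwise both sides vanish. Order the non-zero elements of $\Omega$ cyclically as listed above. Then $\det(\omega,\omega')$ is $1$ if $\omega'$ follows $\omega$, and $-1$ if $\omega'$ precedes $\omega$. Hence $\det(\omega_j,\omega_{j+1})\det(\omega_{j+1},\omega_{j+2})$ is $-1$ if $\omega_j = \omega_{j+2}$ and $1$ otherwise; that is, it equals $-(-1)^{\det(\omega_j,\omega_{j+2})}$. Now multiply over the $n/2$ odd values of $j$, and note that $n/2$ is odd.

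\item Let $L_j$ be the endomorphism $\omega \mapsto \det(\omega_j,\omega)\omega_j$ of $\Z^2$. Then
\begin{equation} \label{e:LL}
L_{j_1} \cdots L_{j_r}(\omega) = \det(\omega_{j_1},\omega_{j_2}) \cdots \det(\omega_{j_{r-1}},\omega_{j_r}) \det(\omega_{j_r},\omega) \, \omega_{j_1}.
\end{equation}
In particular, $\tr(L_j) = 0$, $\tr(L_iL_j) = -\det(\omega_i,\omega_j)^2$ and $\tr(L_1 \cdots L_n) = \delta(\omega_1,\ldots,\omega_n)$. Any $2 \times 2$ matrix $L$ satisfies $L + \adj(L) = \tr(L)I$, and taking adjugates reverses products. Thus $\adj(L_j) = -L_j$ and, as $n$ is even,
\[
L_iL_j + L_jL_i = -\det(\omega_i,\omega_j)^2 I, \qquad L_1 \cdots L_n + L_n \cdots L_1 = \delta(\omega_1,\ldots,\omega_n) I.
\]
We use the first formula to rewrite $L_n \cdots L_1$, by a fixed sequence of transpositions of adjacent factors in which each pair is transposed exactly once. As $\binom{n}{2}$ is odd, the terms $L_1 \cdots L_n$ cancel in the second formula, which becomes
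\[
\delta(\omega_1,\ldots,\omega_n) I = \sum_{i<j} \pm \det(\omega_i,\omega_j)^2 L_{\ell_{ij}(1)} \cdots L_{\ell_{ij}(n-2)},
\]
with signs and orderings depending only on $n$, $i$ and $j$. Now apply the linear map $L \mapsto \det(\tau_1,L\tau_2)\det(\tau_2,\tau_1)$, which sends $I$ to $-1$, and use \eqref{e:LL}. \qedhere
\end{enumerate}
\end{proof}

\subsection{The laws}

Let $F_{2n+4}$ have free basis $X_0,\ldots,X_n,Y_1,\ldots,Y_n,Z_0,Z_1,Z_2$, and let $\mathcal{X} = \{ X_1,\ldots,X_n,Z_1^2,Z_2^2 \}$. For $f,f',f_1,\ldots,f_n \in \mathcal{X}$ and $1 \leq j \leq n$, we set $\gamma_j(f,f') = [Y_j,Z_1,f,f']$ and
\[
\Theta(f_1,\ldots,f_n;f,f') = \prod_{j \text{ odd}} \gamma_1(f_j,f_{j+2}) \cdot \prod_{j=1}^{n-1} \big(1-\gamma_j(f_j,f_{j+1})\big) \cdot \big(1-\gamma_n(f,f')\big) \in \Z F_{2n+4}.
\]
With the signs and orderings given by Lemma~\ref{l:det}\ref{i:det-rel}, let
\[
\alpha_n = \Theta(X_1,\ldots,X_n;X_n,X_1) - \sum_{i<j} \sigma_{ij} \, \Theta(Z_1^2,X_{\ell_{ij}(1)},\ldots,X_{\ell_{ij}(n-2)},Z_2^2;X_i,X_j).
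\]

We call a homomorphism $\rho: F_{2n+4} \to P$ \emph{good} if its composite with the projection $P \to H/H_0 \cong C_2 \times C_2$ kills $X_1,\ldots,X_n$ and sends $Z_1,Z_2$ to a generating pair. We use the same letter for a group homomorphism and for its linear extension to group rings.

\begin{lem} \label{l:good}
If $\rho$ is good, then $\rho(\alpha_n) = 0$.
\end{lem}

\begin{proof}
For each $f \in \mathcal{X}$, the image of $\rho(f)$ in $H$ is an element $(2a,2b,c)$ of $H_0$. Let $\omega(f) \in \Omega$ be the representative of $(a,b)$. As $Z_1$ and $Z_2$ map to generators of $H/H_0$, the vectors $\omega(Z_1^2)$ and $\omega(Z_2^2)$ are distinct and non-zero, and so form a basis of $\Z^2$.

Given $\varphi \in M$ and $h \in H$, let $\widehat\varphi(h)$ be the coefficient of $ab$ in $\varphi(h+(2a,2b,c))$. The function $\widehat\varphi$ is constant on the cosets of $H_0$, and so lies in $M$. Taking second differences, we see that
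\[
[\varphi,(2a,2b,c),(2a',2b',c')] = (ab'+a'b) \, \widehat\varphi.
\]
Now $\rho([Y_j,Z_1])$ lies in $M \times D$; let $\varphi_j$ be its component in $M$. Since $H_0$ centralises $D$, we have
\[
\rho(\gamma_j(f,f')) = \det(\omega(f),\omega(f')) \, \widehat\varphi_j \in M \qquad \text{for all } f,f' \in \mathcal{X}.
\]
In particular $\rho(\alpha_n) \in \Z M$. As $M$ is an elementary abelian $2$-group, it is enough to show that $\chi\rho(\alpha_n) = 0$ for every character $\chi: M \to \{\pm 1\}$.

If $\chi(\widehat\varphi_j) = 1$ for some $j$, then this is clear, since every $\Theta(f_1,\ldots,f_n;f,f')$ has a factor of the form $1-\gamma_j(\cdot,\cdot)$. Otherwise, for all $j$, $f$ and $f'$ we have
\[
\chi\rho(\gamma_j(f,f')) = (-1)^{\det(\omega(f),\omega(f'))} \quad \text{and} \quad \chi\rho(1-\gamma_j(f,f')) = 2\,|\det(\omega(f),\omega(f'))|.
\]
Write $\omega_i = \omega(X_i)$, $\tau_1 = \omega(Z_1^2)$ and $\tau_2 = \omega(Z_2^2)$. By Lemma~\ref{l:det}\ref{i:det-sign}, and as $|\det(\tau_2,\tau_1)| = 1$ and $|\det(\omega_i,\omega_j)| = \det(\omega_i,\omega_j)^2$, we get
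\[
\chi\rho(\alpha_n) = -2^n \Big( \delta(\omega_1,\ldots,\omega_n) - \sum_{i<j} \sigma_{ij} \det(\omega_i,\omega_j)^2 \, \delta(\tau_1,\omega_{\ell_{ij}(1)},\ldots,\omega_{\ell_{ij}(n-2)},\tau_2) \Big).
\]
This is zero by Lemma~\ref{l:det}\ref{i:det-rel}.
\end{proof}

The role of the subgroup $D$ is to deal with the remaining homomorphisms. Let $d_0 = Z_0^8$, $d_1 = [d_0d_0^{Z_2},Z_1]$ and $d_2 = [d_0d_0^{Z_1},Z_2]$, and let
\[
\beta_n = \prod_{r=1}^2 \Big( (1-d_r) \prod_{i=1}^n \big( 1 + [d_r,X_i] + [d_r,X_i]^2 \big) \Big) \in \Z F_{2n+4}.
\]
The group $P/D \cong M \rtimes H$ has exponent dividing $8$, so all values of $d_0$, $d_1$ and $d_2$ in $P$ lie in the abelian normal subgroup $D$.

\begin{lem} \label{l:bad}
If $\rho: F_{2n+4} \to P$ is not good, then $\rho(\beta_n) = 0$.
\end{lem}

\begin{proof}
Suppose that $\rho(\beta_n) \neq 0$, so that $\rho(d_1)$ and $\rho(d_2)$ have order $3$. The group $P$ acts on $D$ through $H/H_0 \cong C_2 \times C_2$. It follows from the definition of $d_1$ and $d_2$ that $\rho(Z_1)$ inverts $\rho(d_1)$ and fixes $\rho(d_2)$, whereas $\rho(Z_2)$ fixes $\rho(d_1)$ and inverts $\rho(d_2)$. Hence the images of $Z_1$ and $Z_2$ generate $H/H_0$, and every non-trivial element of $H/H_0$ inverts $\rho(d_1)$ or $\rho(d_2)$.

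Suppose that $X_i$ has non-trivial image in $H/H_0$ for some $1 \leq i \leq n$. Then $\rho(X_i)$ inverts $d = \rho(d_r)$ for some $r$, and so $\rho([d_r,X_i]) = d^{-2} = d$. Thus $\rho(\beta_n)$ is a multiple of $(1-d)(1+d+d^2) = 0$ in the commutative ring $\Z D$, a contradiction. Therefore $\rho$ is good.
\end{proof}

We now define $s_n = [X_0,d_1,d_1]^{\alpha_n\beta_n}$.

\begin{proof}[Proof of Theorem~\ref{t:Bn}\ref{i:law}]
By Lemmas~\ref{l:good} and \ref{l:bad}, $\alpha_n\beta_n$ is an identity of $\Z P$. The word $[X_0,d_1,d_1]$ is a law of $P$, as $d_1$ takes values in an abelian normal subgroup. The result follows from Lemma~\ref{l:power}.
\end{proof}

\section{Hamiltonian cycles} \label{s:cycles}

In this section we construct the finite ring from which $B_n$ will be built.

Let $\widetilde{R}$ be the polynomial ring over $\F_2$ in variables $p_{ij} = p_{ji}$ (for $1 \leq i < j \leq n$) and $q_i$ (for $1 \leq i \leq n$), graded by total degree. Let $\Lambda$ be the commutative $\F_2$-algebra generated by $x_i,y_i,z_i$ (for $1 \leq i \leq n$) subject to $x_i^2 = y_i^2 = z_i^2 = 0$. Define a ring homomorphism $\widetilde\pi: \widetilde{R} \to \Lambda$ by
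\[
\widetilde\pi(p_{ij}) = x_iy_j+x_jy_i \qquad \text{and} \qquad \widetilde\pi(q_i) = x_iy_i+z_i.
\]
If we give $x_i$ and $y_i$ weight $1$ and $z_i$ weight $2$, then $\widetilde\pi$ sends elements of degree $r$ to elements of weight $2r$. Hence $\ker(\widetilde\pi)$ is a homogeneous ideal.

Let $J$ be the ideal generated by the homogeneous elements of $\ker(\widetilde\pi)$ of degree less than $n$. Let $R = \widetilde{R}/J$, and let $\pi: R \to \Lambda$ be the induced map. Then $R$ is graded, and $\pi$ is injective on the sum of the homogeneous components of degree less than $n$. The squares of the variables lie in $J$, so $R$ is finite.

\begin{lem} \label{l:cycle}
We have $p_{12}p_{23} \cdots p_{n-1,n}p_{n1} \neq 0$ in $R$.
\end{lem}

\begin{proof}
We view a monomial in the $p_{ij}$ as a multigraph on $\{1,\ldots,n\}$. Let $\mathrm{ham}: \widetilde{R} \to \F_2$ be the linear map that sends Hamiltonian cycles to $1$ and all other monomials, including those involving some $q_i$, to $0$. It is enough to show that $\mathrm{ham}(J) = 0$. The component of $J$ of degree $n$ is spanned by elements $q_if$ and $p_{ij}f$ with $f \in \ker(\widetilde\pi)$, and clearly $\mathrm{ham}(q_if) = 0$.

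Fix $i \neq j$. Let $\zeta: \Lambda \to \Lambda$ be the ring endomorphism that fixes each $x_k$ and $y_k$ and sends $z_k$ to $x_ky_k$, so that $\zeta\widetilde\pi(q_k) = 0$. We claim that for all $f \in \widetilde{R}$,
\begin{equation} \label{e:ham}
\mathrm{ham}(p_{ij}f) \text{ is the coefficient of } x_iy_j \prod_{k \neq i,j} x_ky_k \text{ in } \zeta\widetilde\pi(f).
\end{equation}
This implies that $\mathrm{ham}(p_{ij}f) = 0$ for $f \in \ker(\widetilde\pi)$, as required.

To prove \eqref{e:ham}, we may assume that $f$ is a monomial, and that it involves no $q_k$, since otherwise both quantities vanish. Expand $\widetilde\pi(f)$, and read a factor $x_ky_\ell$ as an edge directed from $k$ to $\ell$. The coefficient in question is then the number, modulo $2$, of orientations of $f$ with the following property: the vertex $i$ meets a single edge, which is outgoing; the vertex $j$ meets a single edge, which is incoming; and every other vertex has one incoming and one outgoing edge. Such an orientation exists only if $f$ is a vertex-disjoint union of a path from $i$ to $j$ and $r \geq 0$ cycles (possibly of length $2$), covering all the vertices. In that case there are $2^r$ such orientations. So the coefficient is $1$ precisely when $f$ is a Hamiltonian path from $i$ to $j$, that is, when $p_{ij}f$ is a Hamiltonian cycle.
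\end{proof}

Let $V = \F_2^n$, with basis $v_1,\ldots,v_n$. For $v = \sum_{i \in I} v_i$, we write $x(v) = \sum_{i \in I} x_i$, and define $y(v)$ and $z(v)$ in the same way. We also set
\[
q(v) = \sum_{i \in I} q_i + \sum_{i,j \in I,\ i<j} p_{ij} \in R,
\]
so that
\begin{equation} \label{e:q}
\pi(q(v)) = x(v)y(v)+z(v).
\end{equation}
Finally, we adjoin commuting variables $\eta_1,\ldots,\eta_n$ with $\eta_j^2 = 0$ to $R$ and to $\Lambda$, and denote the resulting rings by $R[\eta]$ and $\Lambda[\eta]$. We give the $\eta_j$ degree $0$, and write $R[\eta]_{\leq r}$ for the sum of the homogeneous components of degree at most $r$. The map $\pi$ extends to $\pi: R[\eta] \to \Lambda[\eta]$, fixing each $\eta_j$, and
\begin{equation} \label{e:inj}
\pi \text{ is injective on } R[\eta]_{\leq n-1}.
\end{equation}

\section{The groups \texorpdfstring{$B_n$}{Bn}} \label{s:Bn}

We now construct $B_n$, and complete the proofs of Theorems~\ref{t:Bn} and \ref{t:main}.

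Let $K = \Z/4 \times \Z/4 \times V$, and let $K_0 = \{ (k_1,k_2,v) \in K \mid k_1,k_2 \text{ even} \}$. Let $N$ be the elementary abelian $2$-group, written multiplicatively, with basis $\{ \varepsilon_{j,k} \mid 1 \leq j \leq n,\ k \in K \}$. The group $K$ acts on $N$ by $\varepsilon_{j,k}^{k'} = \varepsilon_{j,k+k'}$, and on $D$ through the signs $(-1)^{k_1}$ and $(-1)^{k_2}$, as in Definition~\ref{d:P}. We set
\[
\Gamma = (N \times D) \rtimes K.
\]
Define $\Phi: K \to R$ by $\Phi(k_1,k_2,v) = q(v)$ on $K_0$ and $\Phi = 0$ outside $K_0$. Since $\eta_j^2 = 0$, we have $(1+\eta_jf)(1+\eta_jf') = 1+\eta_j(f+f')$ for all $f,f' \in R$. In particular these elements have square $1$, and so there is a ring homomorphism
\[
\psi: \Z N \to R[\eta], \qquad \psi(\varepsilon_{j,k}) = 1+\eta_j\Phi(k).
\]
This makes $R[\eta]$ into a $\Z N$-module. Let
\[
W_n = R[\eta] \otimes_{\Z N} \Z\Gamma = \bigoplus_{g \in D \rtimes K} R[\eta] \otimes g
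\]
be the induced $\Z\Gamma$-module; it is finite, and $2W_n = 0$. We define $B_n = W_n \rtimes \overline\Gamma$, where $\overline\Gamma$ is the image of $\Gamma$ in $\Aut(W_n)$.

\subsection{A law that fails}

\begin{proof}[Proof of Theorem~\ref{t:Bn}\ref{i:fail}]
Consider the substitution $\rho: F_{2n+4} \to \Gamma$ given by $X_0 \mapsto 1$ and
\[
X_i \mapsto (0,0,v_i), \quad Z_1 \mapsto (1,0,0), \quad Z_2 \mapsto (0,1,0), \quad Y_j \mapsto \varepsilon_{j,0}, \quad Z_0 \mapsto (1,1) \in D
\]
for $1 \leq i,j \leq n$. Let $f,f' \in \mathcal{X}$. Then $\rho(f)$ and $\rho(f')$ lie in $K_0$; let $v$ and $v'$ be their components in $V$. The element $\rho(\gamma_j(f,f'))$ is the product of the $\varepsilon_{j,k}$, where $k$ runs over the eight subsums of $\rho(Z_1)+\rho(f)+\rho(f')$. The four subsums involving $\rho(Z_1)$ lie outside $K_0$, and so
\[
\psi\rho(1-\gamma_j(f,f')) = \eta_j \big( q(v)+q(v')+q(v+v') \big).
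\]
This is equal to $0$ if $f = Z_1^2$, and to $\eta_jp_{i\ell}$ if $f = X_i$ and $f' = X_\ell$ with $i \neq \ell$. Thus $\psi\rho$ kills every summand in the definition of $\alpha_n$ except the first, and $\psi\rho(\alpha_n)$ is a unit multiple of $\eta_1 \cdots \eta_n \, p_{12}p_{23} \cdots p_{n1}$. By Lemma~\ref{l:cycle}, $\psi\rho(\alpha_n) \neq 0$.

A direct computation shows that $d = \rho(d_1)$ and $d' = \rho(d_2)$ are the generators $(1,0)$ and $(0,1)$ of $D$. As $K_0$ centralises $D$, we have $\rho(\beta_n) = 3^{2n}(1-d)(1-d')$.

Now evaluate $s_n$ in $B_n$, sending $X_0$ to $1 \otimes 1 \in W_n$ and the other variables to the images in $\overline\Gamma$ of their values under $\rho$. The word $[X_0,d_1,d_1]$ takes the value $1 \otimes (1-d)^2$. Since $N$ commutes with $D$, $(1-d)^3 = 3(d^2-d)$ and $2W_n = 0$, the word $s_n$ takes the value
\begin{equation} \label{e:value}
\big(1 \otimes (1-d)^2\big) \cdot \rho(\alpha_n\beta_n) = \psi\rho(\alpha_n) \otimes (d+d^2)(1+d') \neq 0.
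\end{equation}
Hence $s_n$ is not a law of $B_n$.
\end{proof}

\subsection{Reduction modulo 2} \label{ss:red}

Our next step is to relate $\pi\psi$ to a family of integral characters of $N$ that come from $P$.

Let $T = \{0,1\}^{4n}$, with coordinates $a_i,b_i,c_i,e_i$ (for $1 \leq i \leq n$). A point $t \in T$ defines linear maps $a,b,c: V \to \F_2$, sending $v_i$ to $a_i$, $b_i$ and $c_i$ respectively, and hence a homomorphism
\[
\kappa_t: K \to H, \qquad \kappa_t(k_1,k_2,v) = (k_1+2a(v),\ k_2+2b(v),\ c(v)).
\]
Note that $k$ and $\kappa_t(k)$ act on $D$ in the same way. Let $\varphi_0 \in M$ be the function that vanishes outside $H_0$ and satisfies $\varphi_0(2a,2b,c) = ab+c$. We define homomorphisms $\theta_t: N \to M$ and $\chi_t: N \to \{\pm 1\}$ by
\[
\theta_t(\varepsilon_{j,k}) = e_j \, \varphi_0^{\kappa_t(k)} \qquad \text{and} \qquad \chi_t(\mu) = (-1)^{\theta_t(\mu)(0)}.
\]
Then $\theta_t(\mu^k) = \theta_t(\mu)^{\kappa_t(k)}$ for all $\mu \in N$ and $k \in K$.

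\begin{lem} \label{l:reduction}
If $\xi \in \Z N$ satisfies $\chi_t(\xi) = 0$ for all $t \in T$, then $\pi\psi(\xi) = 0$.
\end{lem}

\begin{proof}
Let $\varpi = \sqrt[3]{2}$, so that $\Z[\varpi]/(\varpi) = \F_2$. Regard the coordinates on $T$ as integer-valued functions, and let $\mathcal{O}$ be the $\Z[\varpi]$-algebra of functions $T \to \Z[\varpi]$ generated by $\varpi a_i$, $\varpi b_i$, $\varpi^2 c_i$ and $\varpi e_i$ for $1 \leq i \leq n$. The square of each generator is $\varpi$ or $\varpi^2$ times that generator, and the square-free monomials in the generators are linearly independent. These monomials therefore form a $\Z[\varpi]$-basis of $\mathcal{O}$, and there is an isomorphism $\mathcal{O}/\varpi\mathcal{O} \cong \Lambda[\eta]$ sending the generators to $x_i$, $y_i$, $z_i$ and $\eta_i$ respectively.

We claim that for each $\mu \in N$, the function $t \mapsto \chi_t(\mu)$ lies in $\mathcal{O}$ and reduces to $\pi\psi(\mu)$ modulo $\varpi$. By linearity the same then holds for all elements of $\Z N$, which proves the Lemma.

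It is enough to prove the claim for $\mu = \varepsilon_{j,k}$. If $k \notin K_0$, then $\chi_t(\mu) = 1$ for all $t$, and $\psi(\mu) = 1$. So let $k = (2r,2r',v)$, where $r,r' \in \{0,1\}$ and $v = \sum_{i \in I} v_i$. Then $\theta_t(\mu)(0) = e_j\big((r+a(v))(r'+b(v))+c(v)\big)$. As $(-1)^f = 1-2f$ for $f \in \{0,1\}$, we get
\[
\chi_t(\mu) = \prod_{i,\ell \in I} (1-2e_ja_ib_\ell) \cdot \prod_{i \in I} (1-2e_jc_i) \cdot (1-2rr'e_j) \prod_{i \in I} (1-2r'e_ja_i)(1-2re_jb_i).
\]
Now $2e_ja_ib_\ell = (\varpi e_j)(\varpi a_i)(\varpi b_\ell)$ and $2e_jc_i = (\varpi e_j)(\varpi^2c_i)$, whereas $2e_j$, $2e_ja_i$ and $2e_jb_i$ lie in $\varpi\mathcal{O}$. Hence this function lies in $\mathcal{O}$, and it reduces to
\[
\prod_{i,\ell \in I} (1+\eta_jx_iy_\ell) \prod_{i \in I} (1+\eta_jz_i) = 1+\eta_j\big(x(v)y(v)+z(v)\big).
\]
By \eqref{e:q}, this is $\pi\psi(\mu)$.
\end{proof}

\subsection{Identities in few variables}

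Given a subspace $U \leq V$, we set
\[
K_U = \Z/4 \times \Z/4 \times U, \qquad \Gamma_U = (N \times D) \rtimes K_U \qquad \text{and} \qquad N_U = [N,K_0 \cap K_U].
\]
As $K$ is abelian, $N_U$ is normal in $\Gamma$. The next result says that, when $U$ is small, the ring $\Z N_U$ does not detect the difference between $\psi$ and $\pi\psi$.

\begin{lem} \label{l:degree}
If $\dim U \leq m$, then $\psi(\Z N_U) \subseteq R[\eta]_{\leq 3m}$. In particular, if moreover $3m < n$ and $\xi \in \Z N_U$ satisfies $\chi_t(\xi) = 0$ for all $t \in T$, then $\psi(\xi) = 0$.
\end{lem}

\begin{proof}
For each $k \in K$ the map $\mu \mapsto [\mu,k]$ is an endomorphism of $N$, and $[\mu,k+k'] = [\mu,k][\mu^k,k']$. The group $K_0 \cap K_U$ is generated by $(2,0,0)$, $(0,2,0)$ and at most $m$ elements of the form $(0,0,u)$. Hence every element of $N_U$ is a product of commutators $[\mu,k]$, one for each of these generators $k$. If $k$ is $(2,0,0)$ or $(0,2,0)$, then $\Phi$ is invariant under translation by $k$, and so $\psi([\mu,k]) = 1$. It is thus enough to show that $\psi([\mu,k]) \in R[\eta]_{\leq 3}$ when $k = (0,0,u)$.

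In this case we have $\psi([\mu,k]) = \prod_{j=1}^n (1+\eta_jf_j)$, where each $f_j \in R$ is a sum of elements of the form $q(v)+q(v+u)$. By \eqref{e:q}, each $\pi(f_j)$ lies in the ideal of $\Lambda$ generated by $x(u)$, $y(u)$ and $z(u)$. These three generators have square zero, so the fourth power of this ideal is zero. Therefore a product of any four of the $f_j$ lies in $\ker(\pi)$; as it has degree $4 < n$, it is zero in $R$. Hence $\psi([\mu,k]) \in R[\eta]_{\leq 3}$, as required.

The last statement follows from Lemma~\ref{l:reduction} and \eqref{e:inj}.
\end{proof}

\begin{prop} \label{p:local}
If $3m < n$, then every identity of $A$ in $m$ variables is an identity of $W_n$.
\end{prop}

\begin{proof}
Let $\alpha \in \Z F_m$ be an identity of $A$, let $g_1,\ldots,g_m \in \Gamma$, and let $\xi = \alpha(g_1,\ldots,g_m)$. The elements $g_i$ lie in $\Gamma_U$ for some $U$ with $\dim U \leq m$, and $\rho(\xi)$ annihilates $A$ for every homomorphism $\rho: \Gamma_U \to P$. Write
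\[
\xi = \sum_\ell \xi_\ell \, \mu_\ell \, \bar{d}_\ell \, k_\ell,
\]
where $\xi_\ell \in \Z N_U$, $\mu_\ell \in N$, $\bar{d}_\ell \in D$ and $k_\ell \in K_U$, and the elements $\mu_\ell \bar{d}_\ell k_\ell$ lie in distinct cosets of $N_U$. We claim that
\begin{equation} \label{e:claim}
\chi_t(\xi_\ell^g) = 0 \qquad \text{for all } \ell, \text{ all } t \in T \text{ and all } g \in K.
\end{equation}

Fix $t$ and $g$. To separate the cosets of $N_U$, we construct a homomorphism $\Gamma_U \to P$ for each pair of homomorphisms $\lambda: N/N_U \to \F_2$ and $\nu: U \to \F_2$. For $\mu \in N$, define $\theta^\lambda(\mu): H \to \F_2$ by
\[
\theta^\lambda(\mu)(h_1,h_2,h_3) = \lambda\big(\mu^{(h_1,h_2,0)}\big).
\]
The group $K_0 \cap K_U$ acts trivially on $N/N_U$. It follows that $\theta^\lambda(\mu)$ is constant on the cosets of $H_0$, and so lies in $M$, and that $\theta^\lambda(\mu^k) = \theta^\lambda(\mu)^{\kappa_t(k)}$ for all $k \in K_U$. Let $\mathbf{1} \in M$ be the constant function with value $1$; it is a central involution in $P$. We may therefore define a homomorphism $\rho = \rho_{\lambda,\nu}: \Gamma_U \to P$ by
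\[
\rho(\mu) = \theta_t(\mu^g)+\theta^\lambda(\mu), \qquad \rho(d) = d, \qquad \rho(k) = \mathbf{1}^{\nu(u)} \kappa_t(k)
\]
for $\mu \in N$, $d \in D$ and $k \in K_U$, where $u$ is the component of $k$ in $U$.

Let $u_\ell$ be the component of $k_\ell$ in $U$. As $\lambda$ vanishes on $N_U$, we have
\[
0 = a_0 \cdot \rho_{\lambda,\nu}(\xi) = \sum_\ell \chi_t(\xi_\ell^g) \, \chi_t(\mu_\ell^g) \, (-1)^{\lambda(\mu_\ell)+\nu(u_\ell)} \, a_0 \bar{d}_\ell \kappa_t(k_\ell).
\]
Fix an index $i$, multiply this equation by $(-1)^{\lambda(\mu_i)+\nu(u_i)}$, and sum over all $\lambda$ and $\nu$. By orthogonality of characters, and as $A$ is torsion-free, we obtain
\[
\sum_{\ell:\ \mu_\ell \in \mu_iN_U,\ u_\ell = u_i} \chi_t(\xi_\ell^g) \, \chi_t(\mu_\ell^g) \, a_0 \bar{d}_\ell \kappa_t(k_\ell) = 0.
\]
The pairs $(\bar{d}_\ell,k_\ell)$ in this sum are distinct, and $\kappa_t$ is injective on $\Z/4 \times \Z/4 \times \{u_i\}$. Hence the elements $a_0 \bar{d}_\ell \kappa_t(k_\ell)$ are distinct members of a basis of $A$. Since $\chi_t(\mu_i^g) = \pm 1$, it follows that $\chi_t(\xi_i^g) = 0$. This proves \eqref{e:claim}.

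Now $\xi_\ell^g \in \Z N_U$, so Lemma~\ref{l:degree} gives $\psi(\xi_\ell^g) = 0$ for all $g \in K$. As $N \times D$ centralises $N$, the same holds for all $g \in \Gamma$. Therefore
\[
(f \otimes g) \cdot \xi_\ell = f\psi(g\xi_\ell g^{-1}) \otimes g = 0
\]
for all $f \in R[\eta]$ and $g \in \Gamma$. Thus each $\xi_\ell$ annihilates $W_n$, and hence so does $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Bn}\ref{i:local}]
The module $W_n$ has the same identities over $\Gamma$ and over $\overline\Gamma$, and $\overline\Gamma$ acts faithfully. So the result follows from Proposition~\ref{p:local} and Lemma~\ref{l:transfer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The group $P$ is metabelian by construction. An element of $P$ that fixes $a_0$ lies in $M$, and $\varphi \in M$ multiplies $a_0h$ by $(-1)^{\varphi(-h)}$ for each $h \in H$. Hence $P$ acts faithfully on $A$.

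Let $G$ be either $A \rtimes P$ or $\Z \wr P$. As $A$ is a cyclic $\Z P$-module, there are surjective homomorphisms $\Z \wr P \to G \to A \rtimes P$. Any finite set $S$ of laws of $G$ is contained in $F_m$ for some $m$. Choose $n \geq 6$ with $n \equiv 2 \pmod 4$ and $n > 3m$. The elements of $S$ are laws of $A \rtimes P$, and so of $B_n$ by Theorem~\ref{t:Bn}\ref{i:local}. By parts \ref{i:law} and \ref{i:fail}, however, $s_n$ is a law of $G$ and not of $B_n$. Thus $G$ is not finitely based.
\end{proof}

\section{Flat manifolds, modules and finite quotients} \label{s:cor}

It remains to prove Corollary~\ref{c:more}. For part \ref{i:flat} we use two classical results. Suppose that $r \geq 2$ and that $L$ is a normal subgroup of finite index in $F_r$. Then $F_r/[L,L]$ embeds in $\Z^r \wr (F_r/L)$ \cite{magnus}, and it is the fundamental group of a closed flat Riemannian manifold \cite{ak}.

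\begin{proof}[Proof of Corollary~\ref{c:more}] ~
\begin{enumerate}[label=(\roman*)]
\item Choose a surjective homomorphism $F_r \to \Z \wr P$, let $L$ be the kernel of its composite with the projection to $P$, and let $G = F_r/[L,L]$. Then $G$ is polycyclic. It maps onto $\Z \wr P$, and it embeds in $\Z^r \wr P$ and hence in $(\Z \wr P)^r$. So $G$ has the same laws as $\Z \wr P$, and is not finitely based by Theorem~\ref{t:main}.

\item Every identity of $\Z P$ is an identity of $A$. By Proposition~\ref{p:local}, any finite set of identities of $\Z P$ or of $A$ therefore holds in $W_n$ when $n$ is large enough. But $\alpha_n\beta_n$ is an identity of both $\Z P$ and $A$ by Lemmas~\ref{l:good} and \ref{l:bad}, and it is not an identity of $W_n$ by \eqref{e:value}.

\item Fix $m$, and choose $n \geq 6$ with $n \equiv 2 \pmod 4$ and $n > 3m$. Let $E = \prod_\rho \Z P$, where $\rho$ runs over the finitely many homomorphisms $F_m \to P$. Let $\iota: \Z F_m \to E$ be the evaluation map, with image $E_0$, so that $\ker(\iota)$ is the set of identities of $\Z P$ in $m$ variables. The abelian group $E/E_0$ is finitely generated, and so its torsion subgroup is finite. Hence $E_0 \cap 2^rE \subseteq 2E_0$ for all sufficiently large $r$.

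For such $r$, every identity of the module $\Z P/2^r\Z P$ in $m$ variables lies in $\ker(\iota)+2\Z F_m$. It is therefore an identity of $W_n$, by Proposition~\ref{p:local} and since $2W_n = 0$. By Lemma~\ref{l:transfer}, $B_n$ satisfies all the laws of $C_{2^r} \wr P$ in $m$ variables. On the other hand, $B_n$ does not satisfy $s_n$, which is a law of the quotient $C_{2^r} \wr P$ of $\Z \wr P$. So the laws of $C_{2^r} \wr P$ have no basis in $m$ variables. \qedhere
\end{enumerate}
\end{proof}

\begin{rmk}
The groups in Theorem~\ref{t:main} have derived length $3$, which is the smallest possible by \cite{cohen}. We have not tried to minimise the rank of $A$, and we do not know the least dimension of a crystallographic group that is not finitely based.
\end{rmk}

\end{document}
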